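\documentclass{amsart}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem*{lem}{Lemma}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\Spin}{\mathrm{Spin}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[1]{\langle #1\rangle}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\Ad}{Ad}

\begin{document}
\title[The Hopf conjecture and low cohomogeneity]{The Hopf conjecture for
manifolds with low cohomogeneity and a counterexample with symmetry rank one}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass{53C20}

\begin{abstract}
  We prove that a compact even-dimensional manifold with positive sectional
  curvature has positive Euler characteristic if a nontrivial compact connected
  Lie group $G$ acts on it effectively and isometrically with principal isotropy
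  group $H$ and cohomogeneity $k$, where $k-(\rank G-\rank H)\le 9$. The only
  possible exception is $G=\SO(3)$ in dimension $12$. The bound $9$ is optimal:
  we construct a metric of positive sectional curvature on $S^7\times S^7$ that
  is invariant under $\SU(2)$. In particular, the Hopf conjecture is false for
  manifolds with an isometric circle action.
\end{abstract}

\maketitle

In dimensions two and four the Gauss-Bonnet integrand of a positively curved
metric is positive. The Hopf conjecture predicted that the resulting inequality
$\chi(M)>0$ holds for compact positively curved manifolds of every even
dimension. According to recent preprints it does not. After Brendle and Hung
\cite{BH} had found positive curvature on $S^2\times S^2$, Guo, Fang and Lu
\cite{GFL} obtained it on $S^3\times S^3$, and Li and Petersen \cite{LP} on
$S^7\times S^7$. The question is now how much symmetry makes the conjecture true.

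P\"uttmann and Searle \cite{PS} showed that it suffices to have an isometric
action of a compact group $G$ with principal isotropy group $H$ and cohomogeneity
$k$ such that $k-(\rank G-\rank H)\le5$. They also treated tori of rank about
$n/4$ in dimension $n$. Rong and Su \cite{RS} lowered the rank to about $n/8$,
which covers circles for $n\le10$ and two-tori for $n\le20$. Kennard \cite{K}
obtained a logarithmic bound for $n$ divisible by four. Rank five suffices in
all even dimensions by Kennard, Wiemeler and Wilking \cite{KWW}, rank four by
Nienhaus \cite{N}, and rank three by Nienhaus and Wulle \cite{NW}.

We show that rank one does not suffice (Theorem\,\ref{t:example}), and that for
nontrivial connected groups the optimal constant in the theorem of P\"uttmann and
Searle for positive curvature is $9$, up to one undecided case. Homology and
cohomology have rational coefficients. We use the following results on a compact
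connected positively curved manifold $M^n$ and isometric actions on it.
\begin{itemize}
\item[(a)] Two compact totally geodesic submanifolds meet if the sum of their
  dimensions is at least $n$ \cite{F}.
\item[(b)] If $N^{n-c}$ is a fixed point component of an action with principal
  orbits of dimension $d$, then $N\to M$ is $(n-2c+1+d)$-connected
  \cite[Theorem 2.1]{W1}.
\item[(c)] If $M/G$ has nonempty boundary, then the set of points that do not lie
  over the boundary deformation retracts to an orbit \cite[Soul Lemma]{GS}.
\item[(d)] Let $M$ be orientable and $n$ even. If $T^3$ acts effectively, then
  $\chi(M)>0$. If $T^2$ acts effectively and its weights at a fixed point
  component $F$ lie on two lines, then the odd Betti numbers of $F$ vanish
  \cite[Theorems A and E]{NW}.
\end{itemize}

\begin{thm}
\label{t:main}
  Let $M^n$ be a compact even-dimensional Riemannian manifold with positive
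  sectional curvature. Let a nontrivial compact connected Lie group $G$ act
  effectively and isometrically on $M$ with principal isotropy group $H$ and
  cohomogeneity $k$, and suppose that
  \begin{gather*}
    k-(\rank G-\rank H)\le 9.
  \end{gather*}
  If $G=\SO(3)$ and $n=12$, suppose also that the universal cover of $M$ has
  $b_3=0$. Then $\chi(M)>0$.
\end{thm}

\begin{proof}
  The action lifts to the orientation cover, so let $M$ be orientable. By (d) we
  may assume that a maximal torus $T$ of $G$ has rank one or two. Its fixed point
  set is nonempty by Berger's theorem and has the same Euler characteristic as
  $M$. The components are totally geodesic, orientable and even-dimensional,
  hence simply connected by Synge's theorem. It suffices to show that their odd
  Betti numbers vanish. Suppose that this fails for a component $F^f$. Then there
  are classes $x,y$ of odd degrees between $3$ and $f-3$ with $0\ne xy\in H^f(F)$.
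  In particular, $f\ge6$.

  Let $N\supset F$ be a fixed point component of a subgroup of $T$, and assume
  that $T$ acts on $N$ with a kernel of codimension one. We claim that
  \begin{gather}\label{e:six}
    \dim N\ge f+6.
  \end{gather}
  The argument is a localization of the kind used in \cite{KWW,NW}. Suppose that
  $\dim N\le f+4$, and pass to the orientation cover of $N$ if necessary. By (b)
  the inclusion $F\to N$ is $(f-2)$-connected, so $x$ and $y$ extend to
  $S^1$-equivariant classes on $N$. By (a) the other fixed point components in
  $N$ are points or two-spheres, and odd classes vanish on them. By the
  localization formula \cite{AB} the integral of the product over $N$ is
  $\int_F xy/e\ne0$, where $e$ is the equivariant Euler class of the normal
  bundle. But this integral is zero since $f<\dim N$. This proves \eqref{e:six}.

  If $T$ has rank two, then by (d) the weights at $F$ occupy at least three
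  lines. By \eqref{e:six} each line contributes at least six dimensions, so
  $n\ge24$. If $T$ has rank one, then $n\ge12$. Our hypothesis gives
  $n\le 9+\dim G+\rank G$. Hence $f=6$, and either $n=12$ and $G$ is $\SU(2)$ or
  $\SO(3)$, or $n=24$ and $G=G_2$.

  Let $n=12$, and regard the action as one of $\SU(2)$. The three normal weights
  at $F$ agree up to sign, since otherwise the kernel of the largest one would
  have a fixed point component violating \eqref{e:six}. A real representation of
  $\SU(2)$ without zero weight has dimension divisible by four, so some point of
  $F$ is not fixed by $\SU(2)$. The tangent plane of its orbit shows that the
  common weight is the root. Thus the action factors through $\SO(3)$, and the
  lemma below applies. The involution $w$ in the lemma fixes a submanifold of
  codimension three, so it reverses the orientation of $F$. Its eigenspaces
  $H_3(F)^\pm$ are therefore Lagrangian for the intersection form. In particular
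  $H_3(F)^+\ne0$, and the lemma gives $b_3(M)\ne0$, contrary to our assumption.

  Let $n=24$ and $G=G_2$. The weights at $F$ occupy exactly three lines, each
  with six dimensions. For $p\in F$, each root of $G$ is a root of the isotropy
  group $G_p$ or a weight of $T_pM$. So $G_p$ has at least three positive roots,
  and its identity component is $\SU(3)$ or $G_2$. In both cases the short roots
  are weights of $T_pM$. For a short root $\alpha$, let $N^{12}\supset F$ be the
  fixed point component of the circle $(\ker\alpha)^0$. The previous paragraph
  applies to the action on $N$ of the group $\SU(2)$ with root $\alpha$. It shows
  that all nonzero weights at $F$ are short roots, that the fixed points of $G$
  in $F$ form a nonempty three-manifold $F_0$, and that $H_3(F)^+\ne0$ injects
  into $H_3(N)$. The normal representation of $\SU(3)$ along $F$ consists of
  three copies of $\C^3$. Hence $N$ is a fixed point component of a subgroup
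  $\SU(2)\subset\SU(3)$, and $H_3(N)\cong H_3(M)$ by (b).

  We get a contradiction by showing that every $z\in H_3(F)^+$ vanishes in $M$.
  The classes of the components of $F_0$ lie in the Lagrangian $H_3(F)^+$, so $z$
  is represented by a cycle in $F\setminus F_0$. There the slice representation
  of $\SU(3)$ is $T_pF\oplus\C^3\oplus\C^3$. Nonzero linearly dependent pairs in
  $\C^3\oplus\C^3$ give a boundary stratum of $M/G$. Independent pairs have finite
  isotropy groups, and do not lie over the boundary since $G$ is connected and
  $M$ is orientable. They form a $2$-connected space, so we can push the cycle
  into them. By (c), $z$ is homologous to a cycle in an orbit $G/K$. Now
  $H_3(G)\to H_3(G/K)$ is onto, by the Hurewicz theorem for $G/K^0$ and
  $\pi_2(K^0)=0$. The orbit map $G\to M$ is null-homotopic because $G$ has a fixed
  point. Hence $z$ vanishes in $M$.
\end{proof}

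The missing lemma extends Wilking's proof of (b) from a fixed point component to
its orbit under a larger group.

\begin{lem}
  Let $\SO(3)$ act isometrically on a compact simply connected positively curved
  manifold $N^{12}$. Let $F^6$ be a fixed point component of $\SO(2)$ with all
  normal weights equal to $1$. Then the fixed points of $\SO(3)$ in $F$ form a
  nonempty three-manifold $F_0$. The Weyl involution $w$ preserves $F$ and acts as
  $-1$ on the normal bundle of $F_0$ in $F$. The $w$-invariant part $H_3(F)^+$ of
  $H_3(F)$ injects into $H_3(N)$.
\end{lem}

\begin{proof}
  For $e\in S^2$ let $F_e$ be the translate of $F$ by a rotation that takes the
  axis of $\SO(2)$ to $e$. If $e\ne\pm e'$, then $F_e\cap F_{e'}=F_0$, and this
  set is nonempty by (a). The weights show that along $F_0$
  \begin{gather*}
    TN=TF_0\oplus(\R^3\otimes\R^3),\qquad TF_e=TF_0\oplus(e\otimes\R^3),
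  \end{gather*}
  where $\SO(3)$ acts on the first tensor factor. This proves all but the last
  claim.

  Let $Y=\SO(3)\times_{\SO(2)}F=S^2\times F$, with its map to $N$. Let $\Omega$ be
  the space of paths $\gamma\colon[0,1]\to N$ together with lifts of both end
  points to $Y$, and let $\Omega^c$ be the subset where the energy is less than
  $c$. As usual we replace these subsets by finite-dimensional manifolds of broken
  geodesics. We claim that
  \begin{gather}\label{e:morse}
    H_3(\Omega,\Omega^\eta)=0\qquad\text{for all $\eta>0$.}
  \end{gather}

  A critical point of positive energy is a geodesic $\gamma$ that is perpendicular
  to some $F_{e_0}$ and $F_{e_1}$ at its ends, and perpendicular to all orbits. Let
  $V$ be a field along $\gamma$ with $V(i)\in TF_{e_i}$, let $\xi$ be a curve in
  $\mathfrak{so}(3)$, and let $K_t$ be the Killing field of $\xi'(t)$. The
  variation $\exp(s\xi(t))\exp_{\gamma(t)}(sV(t))$ has second variation
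  \begin{gather*}
    I(V,\xi)=\int_0^1|V'+K_t|^2-2\ip{V,\nabla_{\gamma'}K_t}
      -\ip{R(V,\gamma')\gamma',V}\,dt.
  \end{gather*}
  The Killing fields of the action give a space of Jacobi fields along $\gamma$ of
  dimension $d\in\{2,3\}$. Their values at $t$, together with the derivatives of
  those that vanish at $t$, form a smooth bundle $\mathcal V$ of rank $d$, and the
  values alone span it for all but finitely many $t$ (see \cite{W2}). Let
  $\mathcal H$ be its complement in $\gamma'^\perp$, of rank $11-d$. On the
  finite-dimensional space of sections $V$ of $\mathcal H$ with $V'\in\mathcal V$
  we have $\ip{V,\nabla_{\gamma'}K_t}=-\ip{V',K_t}$. Choosing $\xi$ linearly in $V$
  with $K_t$ close to $-V'$ in $L^2$, we make $I$ negative definite there. Let
  $r_i$ be the codimension of $\mathcal H(i)\cap TF_{e_i}$ in $TF_{e_i}$. The end
  conditions leave a negative subspace $W$ with
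  \begin{gather*}
    \dim W\ge(6-r_0)+(6-r_1)-(11-d).
  \end{gather*}
  Since $TF_{e_i}$ is perpendicular to the orbit, $\mathcal H(i)\cap TF_{e_i}$ is
  cut out by the functionals $\ip{K'(i),\cdot\,}$, where $K$ is the Killing field
  of an element $\kappa$ that fixes $\gamma(i)$. Let $\phi$ be a function with
  $\phi(i)=1$ and $\phi(1-i)=0$. By the Jacobi equation, the $I$-product of
  $(-\phi K,\phi\kappa)$ with any $(V,\xi)$ is $\pm\ip{K'(i),V(i)}$. These
  variations thus contain an isotropic subspace of dimension $r_0+r_1$ that is
  orthogonal to $W$ and meets the kernel of $I$ trivially. So the index is at
  least $\dim W+r_0+r_1\ge d+1$.

  If $d=2$, then $\gamma$ is fixed by the rotations about an axis $e$, it runs in
  $F_e$ from $F_0$ to $F_0$, and $e_0,e_1\perp e$. Turning $e_1$ about $e$ gives a
  circle of critical points. Write $\gamma'(i)=e\otimes a_i$. Then $r_i=1$ and
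  $\mathcal H(i)\cap TF_{e_i}=TF_0\oplus(e_i\otimes a_i^\perp)$. The rotations about
  $e$ split $\mathcal H$ into a fixed part of rank five and a Hermitian part of
  complex rank two. The first contributes at least $3+3-5=1$ to $\dim W$. In the
  second, the planes $e_i\otimes a_i^\perp$ are Lagrangian. Two Lagrangian planes
  in $\C^2$ share a line once one of them is multiplied by a suitable unit
  scalar. Hence $\dim W\ge2$ for some $e_1$. Altogether, each critical point of
  positive energy has index at least $3$ and is joined by a path of critical
  points to one of index at least $4$.

  Fix $c>0$. On the compact set where the energy is at most $c$, let
  $\mathcal S^j$ be the sheaf with stalks $\varinjlim H^j(U,U\cap\Omega^c)$, taken
  over neighborhoods $U$ in $\Omega$. It is supported on the critical set $C$ at
  level $c$. Near a critical point of index $\lambda$ the energy has the form
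  $c-|x|^2+f(y)$ with $x\in\R^\lambda$. Hence $\mathcal S^j=0$ for $j<3$, and the
  stalk of $\mathcal S^3$ vanishes unless $\lambda=3$ and $f\ge0$ near $0$. In that
  case the Thom class of the $x$-directions generates the stalks at all nearby
  points of $C$. The support of a section of $\mathcal S^3$ is therefore open and
  closed in $C$. It contains no point of index at least $4$, so it is empty. The
  local-to-global spectral sequence gives
  $\varinjlim_{b\downarrow c}H^3(\Omega^b,\Omega^c)=0$. Consequently a class in
  $H^3(\Omega,\Omega^\eta)$ that vanishes on $\Omega^c$ vanishes on some
  $\Omega^b$ with $b>c$. Over a field, vanishing also passes to increasing unions.
  This proves \eqref{e:morse}.

  The set $Z\subset Y\times Y$ of pairs with the same image in $N$ is the union of
  the diagonal, the graph of $(e,x)\mapsto(-e,wx)$, and $S^2\times S^2\times F_0$.
  The components of $F_0$ are positively curved, hence rational homology spheres.
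  By the Mayer-Vietoris sequence the first two pieces generate $H_3(Z)$. For small
  $\eta$ the end point map sends $\Omega^\eta$ into a neighborhood that deforms
  into $Z$. By \eqref{e:morse}, the image of $H_3(\Omega)$ in
  $H_3(F)\oplus H_3(F)$ is thus spanned by classes $(x,x)$ and $(x,wx)$. Now let
  $z\in H_3(F)$ vanish in $N$. The pair $(N,F)$ is $2$-connected by (b) and $F$ is
  simply connected, so $\pi_4(N,F)$ spans $H_4(N,F)$. Hence a multiple of $z$ is
  represented by a sphere that bounds a disk in $N$, and $(0,z)$ lies in the image
  of $H_3(\Omega)$. It follows that $z=wx-x$ for some $x$, so $wz=-z$.
\end{proof}

For $\SO(3)$ in dimension $12$ one has $k-(\rank G-\rank H)\ge8$, so with the
bound $7$ there is no exception in Theorem\,\ref{t:main}. The proof also shows
that an effective isometric $T^2$-action forces $\chi(M)>0$ for $n\le22$.

We turn to the example. Its background, two Cheeger deformations that leave two
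families of flat tori, is that of \cite{LP} with other parameters. Minimizing the
curvature transversally to the flat planes is the method of \cite{BH}. The use of
an invariant tensor for one family and of two height functions for the other comes
from \cite{GFL,LP}, and our last step is related to the shear in \cite{LP}. The
main theorems of \cite{LP} make no assertion about Killing fields, and we do not
rely on them. We choose the perturbation by solving the Codazzi equation, and we
need only second order expansions.

\begin{thm}
\label{t:example}
  Let $\SU(2)$ act on the last two coordinates of $\C^4$ and diagonally on
  $M=S^7\times S^7$. Then $M$ has an invariant metric with positive sectional
  curvature. Here $\chi(M)=0$ and $k-(\rank G-\rank H)=10$.
\end{thm}

\begin{proof}
  The principal isotropy group is trivial and $k=11$, so only the metric is in
  question. We write symmetric tensors as quadratic forms and regard curvature as
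  a function on the bundle of tangent $2$-planes. A compact submanifold $Z$ of this
  bundle is a \emph{nondegenerate zero set} of $g$ if the curvature vanishes on $Z$
  and, near $Z$, dominates a positive multiple of the squared distance to $Z$.
  Expand the curvature of $g+\eps h+\eps^2l$ as
  $S_0+\eps S_1+\eps^2S_2+O(\eps^3)$, suppose that $S_1=0$ on $Z$, and put
  \begin{gather*}
    Q(z)=S_2(z)+\min_v\bigl(dS_1(v)+\tfrac12\Hess S_0(v,v)\bigr),\qquad z\in Z,
  \end{gather*}
  where $v$ runs over the tangent space of the plane bundle at $z$. Apply Taylor's
  formula in $\eps$ and the directions normal to $Z$. It shows that a compact
  subset of $Z$ on which $Q>0$ has a fixed neighborhood where the curvature is
  positive for all small $\eps\ne0$.

  Suppose that $z$ is tangent to a totally geodesic flat surface. Let $K_1,K_2$ be
  the coefficients of $\eps,\eps^2$ in its Gauss curvature, and let $B$ be the
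  first variation of its second fundamental form. For a $g$-orthonormal basis
  $X,Y$ of $z$ the Gauss equation gives
  \begin{gather}\label{e:gauss}
    S_1=K_1,\qquad S_2=K_2+|B(X,Y)|^2-\ip{B(X,X),B(Y,Y)}.
  \end{gather}

  \emph{Step 1: The background.}
  Identify $\Lambda^2\R^8$ with $\mathfrak{so}(8)$ by
  $(x\wedge y)z=\ip{x,z}y-\ip{y,z}x$. A covector at $(p,q)$ is a pair
  $(x,y)\in p^\perp\times q^\perp$, with momentum $\mu=p\wedge x+q\wedge y$. Let a
  subgroup of the diagonal $\SO(8)$ act isometrically, and let $\pi$ be the
  projection to its Lie algebra. The Cheeger deformation \cite{C} with parameter
  $\sigma$ adds $\sigma|\pi\mu|^2$ to the cometric. We compare planes for different
  metrics through their dual planes of covectors. By O'Neill's formula, the
  deformation increases the unnormalized curvature of two covectors by at least
  $\frac14\sigma^3|[\pi\mu_1,\pi\mu_2]|^2$.

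  Let $g_0$ be the Cheeger deformation of a round product with cometric
  \begin{gather}\label{e:cometric}
    \tfrac12(|x|^2+|y|^2)+\tfrac34|p\wedge x+q\wedge y|^2.
  \end{gather}
  It is invariant under $\mathrm O(8)$, under exchanging the factors, and under
  $\tau(p,q)=(p,-q)$. Its curvature dominates a positive multiple of
  $|x_1\wedge x_2|^2+|y_1\wedge y_2|^2+|[\mu_1,\mu_2]|^2$. The first two terms vanish
  exactly on the planes spanned by covectors $(x,0)$ and $(0,y)$, and grow
  quadratically away from them. Let $|x|=|y|=1$, and let $\theta_1,\theta_2$ be the
  principal angles between $E=\operatorname{span}(p,x)$ and
  $E'=\operatorname{span}(q,y)$. Then the third term is
  $\cos^2\theta_1\sin^2\theta_2+\sin^2\theta_1\cos^2\theta_2$. So the curvature grows
  at least quadratically away from the compact submanifolds $Z=\{E=E'\}$ and
  $Z'=\{E\perp E'\}$. We will see that it vanishes on both.

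  The planes in $Z$ are the tangent planes of the tori $T_E=S(E)\times S(E)$. Let
  $m(s)$ parametrize the unit circle $S(E)$ by arc length and put $u=m\wedge m'$.
  We use the coordinates
  \begin{gather*}
    p=m(\varphi+r/2),\qquad q=m(\varphi-r/2),
  \end{gather*}
  in which \eqref{e:cometric} gives $g_0=dr^2+d\varphi^2$ on $T_E$.

  Let $\Spin(7)\supset\SU(4)$ be the stabilizer of the Cayley form $\Phi$ on
  $\R^8=\C^4$. It is transitive on orthonormal pairs and triples, with stabilizers
  $\SU(3)$ and $\SU(2)$. Let $f_1,f_2=if_1,f_3,f_4=if_3$ be the standard real basis
  of the first summand $\C^2$, on which $\Phi$ is the volume form. Each $T_E$ is the
  fixed point set of a conjugate of $\SU(3)$. So it is totally geodesic for every
  $\Spin(7)$-invariant metric, and if it is flat, its tangent planes are critical
  points of the curvature. Therefore $Z$ is a nondegenerate zero set of every
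  $\Spin(7)$-invariant metric near $g_0$ for which the tori are flat, with uniform
  constants and a uniform neighborhood.

  \emph{Step 2: Removing $Z'$.}
  Consider the $\Spin(7)$-invariant metrics
  \begin{gather*}
    g'=g_0+\eps\ip{p,q}\,\Phi(p,dp,q,dq).
  \end{gather*}
  They induce the same metric as $g_0$ on each $T_E$, and they equal $g_0$ at the
  points of the hypersurface $L=\{\ip{p,q}=0\}=\SO(8)/\SO(6)$. At such a point take
  the plane spanned by $(X,0)$ and $(0,Y)$, where $X,Y\perp p,q$ are unit vectors.
  By \eqref{e:cometric}, the metric on $L$ is $4/5$ times the normal homogeneous
  one, with the squared length of the circle fibers over the Grassmannian
  multiplied by $5/4$. Since $[p\wedge X,q\wedge Y]=\pm\ip{X,Y}\,p\wedge q$,
  O'Neill's formula gives the intrinsic curvature
  $\frac54(1-\frac34\cdot\frac54)\ip{X,Y}^2$.

  The $g_0$-second fundamental form of $L$ vanishes on $(X,0)$ and on $(0,Y)$,
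  because the composition of $\tau$ with the reflection in $q^\perp$ preserves both
  lines and reverses the normal. Its mixed entry is a multiple of $\ip{X,Y}$ by
  $\mathrm O(6)$-invariance. Passing to $g'$ adds a nonzero multiple of
  $\eps\Phi(p,dp,q,dq)$ to this form. Hence the $g'$-curvature of the plane is
  \begin{gather}\label{e:hyper}
    \tfrac5{64}\ip{X,Y}^2+\bigl(k_1\ip{X,Y}+k_2\eps\,\Phi(p,X,q,Y)\bigr)^2
  \end{gather}
  with constants $k_1$ and $k_2\ne0$. In particular, $S_0=S_1=0$ on $Z'$.

  Let $z_0\in Z'$ be the plane at $(f_1,f_3)$ spanned by $(f_2,0)$ and $(0,f_4)$.
  The function minimized in $Q(z_0)$ is convex and $\SU(2)$-invariant. So we may
  compute $Q(z_0)$ in the totally geodesic fixed point set $S^3\times S^3$ of
  $\SU(2)$. There $g'$ has the further isometries
  $(p,q)\mapsto(s_1Ap,s_3Aq)$, where $A=\diag(s_1,1,s_3,1)$ and $s_1,s_3=\pm1$. They
  fix $z_0$, and the only directions invariant under all of them are those that
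  turn $X$ and $Y$ within $\operatorname{span}(f_2,f_4)$. So \eqref{e:hyper} gives
  \begin{gather*}
    Q(z_0)=\min_{t\in\R}\bigl(\tfrac5{64}t^2+(k_1t+k_2)^2\bigr)>0.
  \end{gather*}
  Thus for small $\eps\ne0$ the metric $g'$ has positive curvature on a fixed
  neighborhood of the orbit $\Spin(7)z_0$.

  Now let $\pi$ be the projection to $\mathfrak{spin}(7)$. The element
  $\pi(f_1\wedge f_2)$ is nonzero and commutes with $\SU(3)$, so it is a multiple of
  $\diag(3i,-i,-i,-i)$. By transitivity, $E'$ is always an eigenspace of
  $\pi(q\wedge y)^2$. If $E=\operatorname{span}(f_1,f_2)\perp E'$ and the two
  projections commute, then $E'$ is invariant under $\pi(f_1\wedge f_2)$, hence is
  a complex line. Therefore every Cheeger deformation of $g_0$ by $\Spin(7)$ has
  positive curvature outside $Z\cup\Spin(7)z_0$.

  Choose its parameter $\sigma$ small, then $\eps$ small, and apply the same
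  deformation to $g'$. We obtain $\Spin(7)$-invariant metrics $g_1$, arbitrarily
  $C^\infty$-close to $g_0$, that induce $dr^2+c\,d\varphi^2$ on each $T_E$ with a
  constant $c$. They have $Z$ as a nondegenerate zero set, and positive curvature
  on all other planes.

  \emph{Step 3: Bending the tori.}
  In this step the background is $g_0$. For $v\in\R^8$ consider the
  $\Lambda^2\R^8$-valued one-forms
  \begin{gather*}
    \mu_r=p\wedge dp-q\wedge dq,\qquad
    \mu_\varphi=\tfrac12(p\wedge dp+q\wedge dq),\\
    \lambda_\pm=\ip{p,v}\,p\wedge dp\pm\ip{q,v}\,q\wedge dq.
  \end{gather*}
  On $T_E$ they equal $u\,dr$, $u\,d\varphi$ and $u\,d\psi_\pm$, where
  $\psi_\pm=-\ip{u(p\pm q),v}$. With constants $c_1,c_2$ and smooth functions
  $A_1,A_2$ of $\ip{p,q}=\cos r$, put
  \begin{align*}
    h_v={}&c_1\ip{\mu_\varphi,\lambda_-}+c_2\ip{\mu_r,\lambda_+}\\
      &+A_1\ip{p\wedge q\wedge d(p-q),\mu_r\wedge v}
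       +A_2\ip{p\wedge q\wedge d(p+q),\mu_\varphi\wedge v}.
  \end{align*}
  This is a smooth tensor on $M$, linear and $\mathrm O(8)$-equivariant in $v$. Let
  $D$ be the symmetrized covariant derivative on $T_E$. The restriction of $h_v$ to
  $T_E$ is $D(c_1\psi_-d\varphi+c_2\psi_+dr)$. This is a Lie derivative of the flat
  metric, so $S_1=0$ on $Z$. If $v\in E$, then $B=0$ on $T_E$ by symmetry.

  Let $v=e$ be a unit vector perpendicular to $E$. By symmetry, $B$ takes values in
  the span of the orthonormal fields $e_1,e_2$ that point along $(e,-e)$ and
  $(e,e)$, with coefficients that depend only on $r$. Put $f=m(\pi/2)$. The Killing
  field of $f\wedge e$ along $T_E$ is
  \begin{gather*}
    J=\sin\tfrac r2\cos\varphi\,(e,-e)+\cos\tfrac r2\sin\varphi\,(e,e)
     =a\cos\varphi\,e_1+b\sin\varphi\,e_2,
  \end{gather*}
  where by \eqref{e:cometric}
  \begin{gather*}
    a=\frac{2\sin(r/2)}{\sqrt{1+3\sin^2(r/2)}},\qquad
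    b=\frac{2\cos(r/2)}{\sqrt{1+3\cos^2(r/2)}}.
  \end{gather*}
  The fields $e_i$ are parallel in the $r$-direction, since exchanging the factors
  and reflecting in $f^\perp$ fixes the line $\varphi=0$ and $e_2$ and reverses
  $e_1$. Write $\nabla_\varphi e_1=\omega e_2$. The Koszul formula for the Killing
  fields $\partial_\varphi$, $J$ and $[\partial_\varphi,J]$ at $\varphi=0$ reads
  $2(b^2+\omega ab)=b^2-a^2+1$. Since $(a^{-2}-1)(b^{-2}-1)=1/16$, we get
  \begin{gather*}
    \omega=-\kappa ab,\qquad\kappa=15/32.
  \end{gather*}

  The variation formula for the Levi-Civita connection gives
  $\ip{B,J}=D(h_e(\cdot,J))-\frac12\mathcal L_Jh_e$ on $T_E$, and
  $\mathcal L_Jh_e=h_f$ by equivariance. For $v=f$ we have
  $\psi_+=-2\cos\frac r2\cos\varphi$ and $\psi_-=2\sin\frac r2\sin\varphi$. Using
  $p\wedge q=-\sin r\,u$ we find
  \begin{gather*}
    \ip{B,J}=D(P\cos\varphi\,dr+W\sin\varphi\,d\varphi),\\
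    P=\cos\tfrac r2\,\bigl(c_2-(1-\cos r)A_1\bigr),\qquad
    W=-\sin\tfrac r2\,\bigl(c_1+(1+\cos r)A_2\bigr).
  \end{gather*}
  A smooth function that is even about $0$ and $\pi$ is a smooth function of
  $\cos r$. So $P$ and $W$ can be any smooth functions with the parities of $b$ and
  $a$, respectively, about $0$ and $\pi$. Comparing coefficients, we get
  \begin{gather}
    B(\partial_\varphi,\partial_\varphi)=\alpha e_1,\qquad
    B(\partial_r,\partial_\varphi)=\beta e_2,\qquad
    B(\partial_r,\partial_r)=\gamma e_1,\notag\\
    \label{e:PW}
    W=a\alpha,\qquad P=W'-2b\beta,\qquad P'=a\gamma.
  \end{gather}

  We want $B$ to satisfy the Codazzi equation, that is,
  \begin{gather}\label{e:codazzi}
    \alpha'=\kappa ab\beta,\qquad\beta'=-\kappa ab\gamma.
  \end{gather}
  Then $P=a'\alpha-(2-\kappa a^2)b\beta$, and the last equation in \eqref{e:PW}
  becomes
  \begin{gather}\label{e:gamma}
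    \bigl(1-\kappa(2-\kappa a^2)b^2\bigr)\gamma
      =\frac{a''}a\,\alpha+\Bigl(3\kappa a'b-(2-\kappa a^2)\frac{b'}a\Bigr)\beta.
  \end{gather}
  The three coefficients are smooth and even about $0$ and $\pi$. The first is at
  least $1/16$. On $[0,\pi]$ we have $a,b\in[0,1]$, $a'\ge0$, $a''\le0$ and
  $b'\le0$, so the second is nonpositive and the third is nonnegative.

  Solve the linear system \eqref{e:codazzi}, \eqref{e:gamma} with $\alpha(\pi)=0$
  and $\beta(\pi)=-1$. Since $ab$ is odd about $0$ and $\pi$, the solution is even
  about both points. Thus \eqref{e:PW} defines admissible $P$ and $W$, and we fix
  the corresponding $c_1,c_2,A_1,A_2$. As long as $\beta<0$ on
  $[r,\pi]\subset[0,\pi]$, we get successively $\alpha\ge0$, $\gamma\le0$,
  $\beta'\ge0$ and $\beta\le-1$ there. So these inequalities hold on $[0,\pi]$, and
  $\beta^2-\alpha\gamma\ge1$ everywhere.

  Now put $h=h_v+\tau^*h_{v'}$, and let $\rho(E)^2$ be the sum of the squared
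  distances of $v$ and $v'$ from $E$. The map $\tau$ translates $T_E$ and exchanges
  the mutually orthogonal normal subspaces $\{(e,e)\}$ and $\{(e,-e)\}$. Hence the
  form $B$ of $h$ satisfies
  \begin{gather}\label{e:gain}
    |B(\partial_r,\partial_\varphi)|^2
    -\ip{B(\partial_r,\partial_r),B(\partial_\varphi,\partial_\varphi)}\ge\rho^2.
  \end{gather}
  Moreover, $dS_1=0$ at all points of $Z$. Indeed, by the Codazzi equation the
  components $\ip{R(X,Y)Y,\nu}$, with $X,Y$ tangent and $\nu$ normal to $T_E$, have
  zero first variation. So $dS_1$ vanishes along the fibers of the plane bundle. It
  also vanishes along $Z$, and $Z$ is transverse to the fibers on its dense subset
  $p\ne\pm q$.

  If we replace the background $g_0$ by $g_1$, we still have $S_1=0$ on $Z$. Both
  $B$ and $dS_1$ are linear in $(v,v')$, and by $\SU(3)$-symmetry they vanish along
  $T_E$ when $v,v'\in E$. So they differ from their values for $g_0$ by an
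  arbitrarily small multiple of $\rho$. By \eqref{e:gauss} and \eqref{e:gain} we can
  therefore fix $g_1$ such that
  \begin{gather}\label{e:half}
    Q-K_2\ge\tfrac12\rho^2\qquad\text{on $Z$.}
  \end{gather}
  The left side does not depend on $l$. From now on $v=f_1$ and $v'=f_2$. Then
  $\rho(E)$ is comparable to the distance from $E$ to
  $E_0=\operatorname{span}(f_1,f_2)$.

  \emph{Step 4: Removing $Z$.}
  Let $u_0=f_1\wedge f_2$. In the algebra
  $\mathfrak{su}(2)\subset\mathfrak{spin}(7)$ of the first summand $\C^2$ choose
  $\zeta$ with $\ip{\zeta,u_0}\ne0$ and $[\zeta,u_0]\ne0$. We also write $\zeta$ for
  its Killing field. For small $\delta>0$ let $g^\delta$ be the metric that makes
  \begin{gather*}
    (M\times\R,\,g_1+\delta^{-1}dt^2)\to M,\qquad(x,t)\mapsto\exp(t\zeta)x,
  \end{gather*}
  a Riemannian submersion. This family extends smoothly to $g^0=g_1$. Define an
  automorphism $\Pi$ of $TM$ by $\Pi^{-1}X=X+\delta g_1(\zeta,X)\zeta$, and put
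  $\vartheta=g_1(\zeta,\Pi\,\cdot\,)$.

  On $T_E$ we have $g_1(\zeta,\cdot)=c\ip{\zeta,u}d\varphi$. So the surfaces
  $t=\delta c\ip{\zeta,u}\varphi$ in $T_E\times\R$ are horizontal, and they are
  totally geodesic and flat. They project to totally geodesic flat surfaces
  $\Sigma$ in $(M,g^\delta)$ with metric
  \begin{gather*}
    dr^2+c_E\,d\varphi^2,\qquad c_E=c+\delta c^2\ip{\zeta,u}^2.
  \end{gather*}
  Their tangent planes form the set $\Pi^{-1}Z$. By O'Neill's formula it is a
  nondegenerate zero set, and all other planes have positive curvature. Along
  $\Sigma$ we let $E$ and $u$ rotate with $\exp(t\zeta)$; this leaves $c_E$ constant.
  Then on $\Sigma$ we have $\Pi^*\mu_r=u\,dr$, $\Pi^*\mu_\varphi=u\,d\varphi$,
  $dt=\delta\vartheta$, and
  \begin{gather*}
    d\psi_\pm=\ip{u,\lambda_\pm^\delta},\qquad\text{where}\quad
    \lambda_\pm^\delta=\Pi^*\lambda_\pm+\delta\bigl((p\pm q)\wedge\zeta v\bigr)\vartheta.
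  \end{gather*}
  The forms $\lambda^\delta_\pm$ are smooth on $M$, and on $\Sigma$ their components
  perpendicular to $u$ are $O(\delta)$.

  Write $h=\ip{\mu_\varphi,\lambda_1}+\ip{\mu_r,\lambda_2}+h'$, where $h'$ restricts
  to zero on every $T_E$ and the $\lambda_j$ are constant linear combinations of the
  forms $\lambda_\pm$ for $f_1$ and $f_2$. Let $\lambda_j^\delta$ and $\psi_j$ be the
  corresponding combinations. With a constant $\Lambda>0$ put
  \begin{align*}
    h^\delta&=\ip{\Pi^*\mu_\varphi,\lambda_1^\delta}
      +\ip{\Pi^*\mu_r,\lambda_2^\delta}+\Pi^*h',\\
    l^\delta&=\frac{|\lambda_1^\delta|^2}{4c_{E_0}}+\frac{|\lambda_2^\delta|^2}4
      +\Lambda\ip{u_0,\Pi^*\mu_r}^2.
  \end{align*}
  The metric $g^\delta+\eps h^\delta+\eps^2l^\delta$ is invariant under the group
  $\SU(2)$ of the theorem, which lies in $\Spin(7)$ and fixes $f_1$, $f_2$ and
  $\zeta$. Since $c_E-c_{E_0}=O(\delta\rho)$, its restriction to $\Sigma$ is
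  \begin{gather*}
    c_E\Bigl(d\varphi+\frac{\eps\,d\psi_1}{2c_E}\Bigr)^2
    +\Bigl(dr+\frac{\eps\,d\psi_2}2\Bigr)^2
    +\eps^2\Lambda\ip{u_0,u}^2dr^2+\eps^2O(\delta\rho+\delta^2).
  \end{gather*}
  The error is independent of $\Lambda$, and its first two derivatives obey the same
  bound. The first two terms form a flat metric, so $S_1=K_1=0$. The function
  $\ip{u_0,u}^2$ depends only on $t=\delta c\ip{\zeta,u}\varphi$. Hence
  \begin{gather*}
    K_2=\Lambda\delta^2\Delta(E)+O(\delta\rho+\delta^2),\\
    \Delta(E)=-\frac{c^2\ip{\zeta,u}^2}{2c_E}\,
      \frac{d^2}{dt^2}\Big|_{t=0}\ip{u_0,\Ad_{\exp t\zeta}u}^2.
  \end{gather*}
  In particular, $\Delta(E_0)=c^2\ip{\zeta,u_0}^2|[\zeta,u_0]|^2/c_{E_0}>0$.

  At $\delta=0$ both $B$ and $dS_1$ are $O(\rho)$, and they depend smoothly on
  $\delta$, as does the normal Hessian of $S_0$. Since $Q-K_2$ is quadratic in $B$
  and $dS_1$, it differs from the left side of \eqref{e:half} by
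  $O(\delta\rho+\delta^2)$. We conclude that
  \begin{gather*}
    Q\ge\tfrac14\rho^2+\delta^2\bigl(\Lambda\Delta(E)-C\bigr)
    \qquad\text{on $\Pi^{-1}Z$,}
  \end{gather*}
  where $C$ is independent of $\Lambda$ and of small $\delta$. Choose $\Lambda$ such
  that $\Lambda\Delta>C$ on a fixed neighborhood of $E_0$ for all small $\delta$.
  Outside this neighborhood $\rho$ has a positive lower bound, so $Q>0$ everywhere
  once $\delta$ is small. For small $\eps\ne0$ the metric
  $g^\delta+\eps h^\delta+\eps^2l^\delta$ then has positive sectional curvature.
\end{proof}

The Hopf conjecture is thus true for symmetry rank three and false for symmetry
rank one. We have not decided it for rank two, where a counterexample must have
dimension at least $24$. Nor have we decided it for circle actions in dimension
$12$, which include the exceptional case of Theorem\,\ref{t:main}. For nonnegative
curvature we do not improve on \cite{PS}. Raising their bound to $6$, even for
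circle actions on products $M^6\times S^2$, would prove $\chi\ge0$ for all
compact nonnegatively curved six-manifolds.

\begin{thebibliography}{KWW}

\bibitem[AB]{AB}
M.\,F.~Atiyah, R.~Bott, {\em The moment map and equivariant cohomology},
Topology {\bf 23} (1984), 1--28.

\bibitem[BH]{BH}
S.~Brendle, P.\,K.~Hung, {\em A metric on $S^2\times S^2$ with positive sectional
curvature}, arXiv:2608.19068.

\bibitem[C]{C}
J.~Cheeger, {\em Some examples of manifolds of nonnegative curvature},
J.\ Differential Geom. {\bf 8} (1973), 623--628.

\bibitem[F]{F}
T.~Frankel, {\em Manifolds with positive curvature},
Pacific J.\ Math. {\bf 11} (1961), 165--174.

\bibitem[GS]{GS}
K.~Grove, C.~Searle, {\em Differential topological restrictions by curvature and
symmetry}, J.\ Differential Geom. {\bf 47} (1997), 530--559.

\bibitem[GFL]{GFL}
S.~Guo, E.\,X.~Fang, J.~Lu, {\em A metric with positive sectional curvature on
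$S^3\times S^3$}, arXiv:2609.11980.

\bibitem[K]{K}
L.~Kennard, {\em On the Hopf conjecture with symmetry},
Geom.\ Topol. {\bf 17} (2013), 563--593.

\bibitem[KWW]{KWW}
L.~Kennard, M.~Wiemeler, B.~Wilking, {\em Splitting of torus representations and
applications in the Grove symmetry program}, arXiv:2106.14723.

\bibitem[LP]{LP}
X.~Li, P.~Petersen, {\em Positive sectional curvature on $S^7\times S^7$ and
Riemannian submersions onto a factor}, arXiv:2612.08416.

\bibitem[N]{N}
J.~Nienhaus, {\em An improved four-periodicity theorem and a conjecture of Hopf
with symmetry}, arXiv:2211.13151.

\bibitem[NW]{NW}
J.~Nienhaus, D.~Wulle, {\em The Hopf conjecture with $T^3$-symmetry},
arXiv:2610.22173.

\bibitem[PS]{PS}
T.~P\"uttmann, C.~Searle, {\em The Hopf conjecture for manifolds with low
cohomogeneity or high symmetry rank}, Proc.\ Amer.\ Math.\ Soc. {\bf 130} (2002),
163--166.

\bibitem[RS]{RS}
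X.~Rong, X.~Su, {\em The Hopf conjecture for manifolds with abelian group
actions}, Commun.\ Contemp.\ Math. {\bf 7} (2005), 121--136.

\bibitem[W1]{W1}
B.~Wilking, {\em Torus actions on manifolds of positive sectional curvature},
Acta Math. {\bf 191} (2003), 259--297.

\bibitem[W2]{W2}
B.~Wilking, {\em A duality theorem for Riemannian foliations in nonnegative
sectional curvature}, Geom.\ Funct.\ Anal. {\bf 17} (2007), 1297--1320.

\end{thebibliography}
\end{document}
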